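\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Pb{{\mathbb P}}
\def\fff{{\mathcal F}}
\def\vvv{{\mathcal V}}
\def\indic{{\mathbf 1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title{Fine mesh limit of the $H^{2|2}$ model in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lupu, Sabot and Tarrès inverted the coupling of the free field with a loop-soup by means of a reversed Vertex-Reinforced Jump Process. They later obtained fine mesh limits, on the line, of both the reversed and the direct process. We consider the direct process in the plane, whose mixing field is the supersymmetric hyperbolic sigma model. We prove that this model, with positive pinning, has a continuum limit. When the weight $W$ tends to infinity and the mesh is a suitable $a(W)=e^{-(2\pi+o(1))W}$, the exponential of the field converges in law, with no extraction of subsequences. The limit is a non-trivial random measure without atoms, Euclidean covariant and asymptotically free. The occupation measure of the process converges as well. The proof compares lattices of different meshes through expectations of convex functions.
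\end{abstract}
\maketitle

\section{Introduction}

Isomorphism theorems of Ray-Knight type can be run backwards with the help of self-interacting processes. Sabot and Tarrès \cite{ST2} did this for the square of the Gaussian free field, and Lupu, Sabot and Tarrès \cite{LST1} for the signed field. The process of \cite{LST1} moves inside a shrinking cluster and jumps from $x$ to $y$ at rate $W_{x,y}\Phi_y/\Phi_x$, where $\Phi^2$ is the initial squared field minus twice the local time. If the local time is added instead, the clusters are no longer needed, and one gets a time change of the \textit{Vertex-Reinforced Jump Process} (VRJP). The VRJP is a random walk in a random environment \cite{ST1}, given by the supersymmetric hyperbolic sigma model, or $H^{2|2}$ model \cite{DSZ}.

On the line, both processes have fine mesh limits \cite{LST2,LST3}, and so does the associated random Schrödinger operator \cite{RS}. The plane is the critical case. There the VRJP is recurrent and its environment decays at least polynomially \cite{Sab,KP}; see also \cite{BHS}. Since Polyakov \cite{Pol}, two-dimensional sigma models of this kind are expected to be \textit{asymptotically free}: a non-trivial continuum limit should appear when the inverse temperature grows like the logarithm of the inverse mesh. This was proved for hierarchical $O(N)$ models in \cite{GK}. For $O(N)$ models on $\Z^2$, exponential decay and, for $N=4$, the asymptotics of the mass are the subject of the recent preprints \cite{O1,O2,DHY}. For the planar $H^{2|2}$ model we know of no construction of a continuum limit.

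\medskip

In this paper we construct that limit. We first need some notation. A \textit{network} is a finite set $V$ with weights $W_{x,y}=W_{y,x}\ge0$, $x\ne y$, and a \textit{pinning} $\eta_x\geq 0$. We regard $\eta_x$ as the weight of an edge from $x$ to an extra vertex $\partial$, the root, to which all vertices are assumed to be connected. The \textit{field} of the network is $\psi=e^t$, where $t_\partial=0$ and $(t_x)_{x\in V}$ has the probability density
\begin{equation}\label{density}
(2\pi)^{-|V|/2}\exp\Big(-\sum_e W_e(\cosh(t_{e_+}-t_{e_-})-1)-\sum_{x\in V}t_x\Big)\sqrt{\det L_\psi}.
\end{equation}
Here $L_\psi\geq 0$ is the Laplacian of the conductances $c_e=W_e\psi_{e_-}\psi_{e_+}$, with Dirichlet condition at $\partial$. The VRJP $(Y_t)_{t\geq 0}$ jumps from $x$ to $y$ at rate $W_{x,y}(1+\ell_y(t))$, where $\ell$ is its local time.

\begin{theorem}[\textbf{Mixture representation}, \cite{ST1}]\label{ThmST}
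The jump chain of the VRJP on $V\cup\{\partial\}$ started from $\partial$ is a mixture of the reversible Markov chains with conductances $c$, the mixing law being \eqref{density}.
\end{theorem}

Take the square lattice of mesh $\varepsilon$ with constant weight $W$ and pinning $h\varepsilon^2$. Our main result, Theorem \ref{ThmMain}, is that for $\varepsilon=a(W)$ the measure $\psi_x\,dx$ converges in law as $W\to\infty$. The limit does not depend on the orientation of the lattice. Theorem \ref{ThmVRJP} deduces the convergence of the occupation measure of the VRJP. We do not prove convergence of whole trajectories, we do not remove the pinning, and we do not treat the reversed process.

The proof does not follow an effective action through the scales. It rests on Poudevigne's monotonicity \cite{Pou}: raising the weights lowers the expectation of convex functions of $\psi$. We interpolate between a lattice and a finer one, and show that the derivative along the interpolation is a fixed multiple of the derivative in $W$, up to an arbitrarily large power of $1/W$. As in the method of Aizenman and Grimmett \cite{AG}, the error is absorbed by a small change of $W$. These changes are summable over the scales. Only boxes of size polynomial in $W$ have to be analyzed, and in such boxes the field is almost constant.

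\medskip

The text is arranged in four further sections. Section \ref{SecPot} recalls the properties of the random potential and proves moment bounds and a formula for the derivative in the weights. Section \ref{SecRes} states the results, including the comparison of two lattices, Theorem \ref{ThmStep}. That comparison is proved in Section \ref{SecStep}, first on tori and then in the plane. Section \ref{SecLimit} deduces the limit theorems.

\section{The random potential and monotonicity}\label{SecPot}

\subsection{Restriction and conditioning}
Define $2\beta_x=(\eta_x+\sum_{y\in V}W_{x,y}\psi_y)/\psi_x$, the matrix $H=2\beta-W$ on $V$, and $G=H^{-1}$. For $U\subset V$ let $G^U=(H_{U,U})^{-1}$. These inverses have non-negative entries, and
\[
\psi=G\eta,\qquad L_\psi(x,y)=\psi_xH(x,y)\psi_y .
\]
We write $\eta(U)=\sum_{x\in U}\eta_x$, and $R_\psi$ for effective resistance in the conductances $c$.

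\begin{theorem}[\textbf{The random potential}, \cite{STZ,SZ,LW}]\label{ThmPot}
The vector $\beta$ has density
\[
(2/\pi)^{|V|/2}\indic_{\{H>0\}}\,e^{-\frac12\langle 1,H1\rangle-\frac12\langle\eta,G\eta\rangle+\eta(V)}(\det H)^{-1/2}.
\]
\begin{enumerate}
\item $\beta_U$ is the potential of the network on $U$ with the same weights and with pinning $\eta_x+\sum_{y\in V\setminus U}W_{x,y}$. Restrictions of $\beta$ to disjoint sets with no edge between them are independent.
\item Given $\fff_U=\sigma(\beta_{V\setminus U})$, $\psi_U$ and $G_{U,U}$ are the field and the matrix $G$ of the network on $U$ with weights $\check W=W+WG^{V\setminus U}W$, off the diagonal, and pinning $\check\eta=\eta+WG^{V\setminus U}\eta$.
\item $\E[\psi_x]=1$ and $\Cov(\psi_x,\psi_y)=\E[G(x,y)]$.
\end{enumerate}
\end{theorem}

For a vector $p\geq 0$ we always write $X=\langle p,\psi\rangle$ and $u=Gp$, with $u_\partial=0$. By Schur's formula, if $\check p=p+WG^{V\setminus U}p$, then
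\begin{equation}\label{schur}
u_U=G_{U,U}\,\check p,\qquad X=X_0+\langle\check p,\psi_U\rangle,
\end{equation}
where $X_0\ge0$ is $\fff_U$-measurable. Put $g_K(\delta)=\sqrt{K/2\pi}\,e^{-K(\cosh\delta-1)}$. For $U=\{x\}$, (2) says that $t_x$ has conditional density $g_{w_x}(t)e^{-t/2}$, where $w_x=\check\eta_x\geq\eta_x$. Thus $\psi_x$ is conditionally inverse Gaussian with mean $1$ and shape $w_x$, and $R_\psi(x,\partial)=1/(w_x\psi_x)$.

\begin{lemma}\label{LemT}
Let $m=\eta(V)$ and $T=\langle\eta,\psi\rangle$. Then $T$ is inverse Gaussian with mean $m$ and variance $m$. Given $T$, the field on $V$ has, up to a multiplicative constant, the following law: choose $o\in V$ with probability $\eta_o/m$, and take the field with root $o$ and weights $W_{x,y}+\eta_x\eta_y/T$.
\end{lemma}
\begin{proof}
By \eqref{density} and the matrix-tree theorem, under $\psi_o\Pb$ the function $\psi/\psi_o$ is the field on $V\cup\{\partial\}$ with root $o$. Its potential at $\partial$ is $T/2$. By Theorem \ref{ThmPot}, the law of $T$ under $\psi_o\Pb$ depends only on $m$, and given $T$ the weights become $W_{x,y}+\eta_x\eta_y/T$. Now use $(T/m)\Pb=\sum_o(\eta_o/m)\psi_o\Pb$. The law of $T$ is read off the case $|V|=1$.
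\end{proof}

\subsection{Moments}
The next lemma combines a Ward identity with Thomson's principle, a combination that goes back to \cite{DSZ}.

\begin{lemma}\label{LemMom}
Suppose that, for the conductances $W_e$, every vertex is at effective resistance at most $R\le1/8$ from the root. Then $\E[\psi_x^{\pm j}]\le e^{2Rj^2}$ for even $0\le j\le 1/(4R)$, and $\Pb(|t_x|>v)\le 6e^{-v^2/(8R)}$ for $0<v\le1$.
\end{lemma}
\begin{proof}
Integration by parts in the density $g_{w_x}(t)e^{-t/2}$ gives
\[
\E[\psi_x^{-j}]=\E[\psi_x^{2-j}]+(2j-1)\E[\psi_x^{2-j}R_\psi(x,\partial)].
\]
Let $M_j=\max_x\E[\psi_x^{-j}]\in[1,\infty)$. If $I$ is the unit current from $x$ to $\partial$ for the $W_e$, then $R_\psi(x,\partial)\le\sum_eI_e^2/c_e$. Hölder's inequality gives $M_j\le M_{j-2}+2jRM_j$ for $j\geq 2$. Hence $M_j\le e^{4jR}M_{j-2}$ and $M_j\le e^{2Rj^2}$. For positive powers, use $\E[\psi_x^j]=\E[\psi_x^{1-j}]$. The tail bound is Markov's inequality with the largest even $j\le v/(4R)$.
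\end{proof}

Suppose now that any two points of $U\subset V$ are at resistance at most $R\le 1/100$ for the weights inside $U$. Let $\Omega=\osc_Ut$ and $T=\langle\check\eta,\psi_U\rangle$. Since $\check W\ge W$, the two lemmas show that, conditionally on $\fff_U$ and $T$,
\begin{equation}\label{osc}
\Pb(\Omega>1)\le6|U|e^{-1/(32R)},\qquad \E[e^{12\Omega}]\le C|U|,\qquad \E[(\psi_x/\psi_y)^2]\le C\quad(x,y\in U).
\end{equation}

\subsection{The derivative in the weights}
For $e=\{x,y\}$, where $y$ may be the root, let $D_e(v,v')=v_xv'_y-v_yv'_x$. Put $F=u/\psi$ and
\[
D_e=D_e(u,\psi)=\psi_x\psi_y(F_x-F_y),\qquad \delta_e=t_x-t_y,\qquad \sigma_e=\psi_x\psi_yR_\psi(x,y)\le 1/W_e .
\]
Let $\kappa_e=k(\delta_e,\sigma_e)$, where
\[
k(\delta,\sigma)=2\int_0^\infty s\,e^{-2s\cosh(\delta/2)-\sigma s^2/2}ds\ \le\ k(\delta,0)=\frac1{1+\cosh\delta}.
\]
For $\sigma\geq 0$ the function $k$ is positive and has bounded derivatives. The following is a differential form of Poudevigne's theorem, and the reduction to two vertices is his \cite{Pou}.

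\begin{lemma}\label{LemDer}
Assume that $\eta_x>0$ for all $x$. If $f$ is $C^2$ and $f''$ has polynomial growth, then
\[
\frac{\partial}{\partial W_e}\E[f(X)]=-\rho_e,\qquad \rho_e=\E[f''(X)\kappa_eD_e^2].
\]
\end{lemma}
\begin{proof}
Let $U=\{x,y\}\subset V$. Condition on $\fff_U$ and on $T=\check\eta_x\psi_x+\check\eta_y\psi_y$, whose joint law does not involve $W_e$. By Lemma \ref{LemT}, $\delta=\delta_e$ has density $g_KN/\check\eta(U)$, where
\[
K=\check W_e+\check\eta_x\check\eta_y/T=1/\sigma_e,\qquad N(\delta)=\check\eta_xe^{\delta/2}+\check\eta_ye^{-\delta/2}.
\]
We have $\psi_x=Te^{\delta/2}/N$, $\psi_y=Te^{-\delta/2}/N$ and $\det G_{U,U}=\psi_x\psi_y/(TK)$. So \eqref{schur} gives
\[
dX/d\delta=(\check p_x\check\eta_y-\check p_y\check\eta_x)\psi_x\psi_y/T=KD_e .
\]
The operator $\mathcal D=\partial_\delta^2-\frac14$ annihilates $N$ and $NX$. Hence $\mathcal D(Nf(X))=Nf''(X)K^2D_e^2$. Completing the square,
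\[
K^{-2}g_K(\delta)k(\delta,1/K)=8\sqrt{K/2\pi}\,e^{2K}\int_{\cosh(\delta/2)}^\infty(v-\cosh(\delta/2))e^{-2Kv^2}dv .
\]
Applying $\mathcal D$ to this function gives $(\cosh\delta-1-\frac1{2K})g_K=-\partial_Kg_K$. Two integrations by parts in $\int\partial_Kg_K\,Nf(X)d\delta$ prove the formula. For $y=\partial$ the computation is the same, with $U=\{x\}$, $K=w_x$, $N=e^{-\delta/2}$ and no conditioning on $T$. The double exponential tails of \eqref{density} justify the differentiations and make $\rho_e$ continuous in the weights.
\end{proof}

Thus $\E[f(X)]$ is non-increasing in the weights when $f$ is convex. We record three consequences.

First, compare with $W=0$, where the $\psi_x$ are independent. This gives $\Var X\le\sum_xp_x^2/\eta_x$. It also shows that the positive integer moments of $\sum_{x\in U}\eta_x\psi_x$ are at most those of an inverse Gaussian with mean and variance $\eta(U)$.

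Second, take $U$ as in \eqref{osc} and delete the edges leaving it. Lemma \ref{LemT}, Jensen's inequality and \eqref{osc} give
\begin{equation}\label{second}
\E[\psi_x^2]\le C(1+1/\eta(U)),\qquad x\in U.
\end{equation}

Third, $\kappa_{\{x,\partial\}}\le2/\psi_x$ and $\sum_x\eta_x\psi_xF_x^2\le\langle F,L_\psi F\rangle=\langle p,Gp\rangle$. So if $0\le f''\le1$,
\begin{equation}\label{lipeta}
\sum_x\Big|\frac{\partial\,\E[f(X)]}{\partial\log\eta_x}\Big|\le2\sum_xp_x^2/\eta_x .
\end{equation}

\subsection{The whole lattice}
On $\Z^2$, Theorem \ref{ThmPot} (1) defines the law of $\beta$ by consistency. For constant weight $W$ and bounded pinning $\eta\ge\eta_0>0$, let $\psi$ be the increasing limit of $G^U\eta$ as $U\uparrow\Z^2$.

In a finite network, Theorem \ref{ThmST} and the change of root in Lemma \ref{LemT} show that the VRJP started from $x$ first enters $\partial$ from $y$ with probability $\E[G(x,y)]\eta_y$. Before that time it is the VRJP on $V$ killed at rate $\eta$. Consequently $1-\E[(G^U\eta)_x]$ is the probability that the VRJP on $\Z^2$ started from $x$ leaves $U$ before being killed.

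\begin{lemma}\label{LemExit}
If $\eta_0\le W$, the VRJP travels a distance $r$ before being killed with probability at most $Cr^{-1}\sqrt{W/\eta_0}$.
\end{lemma}
\begin{proof}
We may take $\eta\equiv\eta_0$. Let $U$ be a box of diameter $r/2$ and $b_x=\sum_{y\notin U}W_{x,y}$. By translation invariance, the probability is at most $\E\langle\eta,G^Ub\rangle/\eta(U)$.

As in \cite{Pou}, we bound this mean effective weight by an effective conductance. Split the root into two vertices, carrying $\eta$ and $b$, and let $v$ be a function equal to $0$ and $1$ on them. Reveal the potential one vertex at a time. By Theorem \ref{ThmPot}, revealing $x$ replaces its edges, of current weights $w_y$, by edges $\{y,y'\}$ of mean weight $w_yw_{y'}/\sum w$. The mean Dirichlet energy of $v$ therefore does not increase. Its final value is $\langle\eta,G^Ub\rangle$. If $v$ decreases linearly to $0$ over a boundary layer of width $\sqrt{W/\eta_0}$, its initial value is at most $Cr\sqrt{W\eta_0}$. If the layer does not fit in $U$, there is nothing to prove.
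\end{proof}

So $\E[\psi_x]=1$ on $\Z^2$. Suppose that a torus and $\Z^2$ have the same weights and pinning near $U$. Their potentials can be coupled to agree on $U$. Both fields have mean one and dominate $G^U\eta$, so their $L^1$ distance at $x$ is at most twice the exit probability. In particular, monotonicity and its three consequences extend to $\Z^2$. We also obtain the isomorphism formula of \cite{BHS}:
\begin{equation}\label{iso}
\Cov(\psi_x,\psi_y)=\E_x\Big[\int_0^\infty\indic_{\{Y_t=y\}}e^{-\langle\eta,\ell(t)\rangle}dt\Big].
\end{equation}

\section{The fine mesh limit}\label{SecRes}

\subsection{Convergence of the field}
Identify $\Z^2$ with $\Z[i]\subset\C$. We allow a complex mesh $\varepsilon\ne0$, whose argument is the orientation of the lattice. The \textit{cell} of $x$ is $\varepsilon(x+[-\frac12,\frac12)^2)$. Given functions $h>0$ and $p\ge0$ on $\C$, let $\eta_x$ and $p_x$ be their integrals over the cell of $x$. Let $\psi$ be the field with weight $W$ and pinning $\eta$. We denote by $\Psi_{W,\varepsilon,h}$ the measure with density $\psi_x$ on the cell of $x$, so that $\Psi_{W,\varepsilon,h}(p)=X$.

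\begin{theorem}[\textbf{Continuum limit}]\label{ThmMain}
There is a continuous decreasing function $a$, with $\log a(W)\sim-2\pi W$, with the following property. Let $h>0$ be Lipschitz and constant outside a compact set. As
\begin{equation}\label{regime}
W\to\infty,\qquad|\varepsilon|/a(W)\to1,
\end{equation}
$\Psi_{W,\varepsilon,h}$ converges in law, for the vague topology and with all moments, to a random measure $\Psi_h$. Moreover:
\begin{enumerate}
\item $\E[\Psi_h]$ is the Lebesgue measure, and a.s.\ $\Psi_h$ has no atoms. The image of $\Psi_h$ by an isometry $\phi$ has the law of $\Psi_{h\circ\phi^{-1}}$.
\item There are $p,q\ge0$ with disjoint supports such that $\Cov(\Psi_h(p),\Psi_h(q))>0$.
\item For constant $h>1$, let $W_h=(\log h)/(4\pi)$ and $r_h=\sqrt{W_h/h}$. For every compactly supported Lipschitz $p\geq 0$,
\[
\lim_{h\to\infty}W_h\Var\Big(r_h^{-2}\int p(x/r_h)\Psi_h(dx)\Big)=\langle p,(1-\Delta)^{-1}p\rangle .
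\]
\end{enumerate}
\end{theorem}

Other positive finite limits of $|\varepsilon|/a(W)$ reduce to \eqref{regime} by a dilation. Item (2) excludes a deterministic limit and a limit with independent values. Item (3) is asymptotic freedom: at the scale $r_h$, the covariance is that of a massive free field whose inverse temperature grows like $\frac1{2\pi}\log(1/r_h)$.

\subsection{Convergence of the occupation measure}
Let $Y$ be the VRJP on $\Z^2$ with weight $W$, started from $0$. Put $Y^\varepsilon_t=\varepsilon Y_{t/|\varepsilon|^2}$ and $\mu^\varepsilon_t=\int_0^t\delta_{Y^\varepsilon_s}ds$.

\begin{theorem}\label{ThmVRJP}
Under \eqref{regime}, $\mu^\varepsilon_t$ converges in law for the weak topology, for every $t>0$. If $\zeta$ is an independent exponential time of rate $h$, the pair $(Y^\varepsilon_\zeta,\mu^\varepsilon_\zeta)$ converges in law too. The limits are rotation invariant. If $Z_h$ is the limit of $Y_\zeta^\varepsilon$, then as $h\to\infty$, $Z_h/r_h$ converges to the law with characteristic function $(1+|\xi|^2)^{-1}$.
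\end{theorem}

The displacement at a short exponential time of mean $t$ is thus of order $\sqrt{t\log(1/t)}$, so the limit is not Brownian.

\subsection{One step of refinement}
From now on $f(x)$ is either $x^2/2$ or $-\log(1+x)$, and
\[
\vvv(W,\varepsilon)=\E[f(\Psi_{W,\varepsilon,h}(p))].
\]
This is a non-increasing function of $W$.

\begin{theorem}[\textbf{Comparison of two lattices}]\label{ThmStep}
Let $z\in\{3,2+i,2-i\}$. There are a constant $A_0$ and a function $R_z$ satisfying
\begin{gather}
R_z(W)=W+\frac{\log|z|}{2\pi}+o(1),\label{oneloop}\\
R_z(W')-R_z(W)=W'-W+O(W^{-4/3})\qquad\text{for }|W'-W|\le1,\label{slow}
\end{gather}
such that the following holds for all large $W$. Assume that
\begin{equation}\label{adm}
e^{-W^{5/4}}\le|\varepsilon|\le W^{-A_0},\qquad W^{-1}\le h\le W^2,\qquad0\le p\le W\indic_{[-W,W]^2}.
\end{equation}
If $z\ne3$, assume also that $h$ and $p$ are $W$-Lipschitz. Then
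\[
\vvv(R_z(W)+W^{-2},\varepsilon/z)-W^{-5}\le\vvv(W,\varepsilon)\le\vvv(R_z(W)-W^{-2},\varepsilon/z)+W^{-5}.
\]
\end{theorem}

\section{Proof of Theorem \ref{ThmStep}}\label{SecStep}

We fix a large exponent $A$, say $A=300$. A second exponent $A'$ will be chosen much larger. Throughout, $W$ is large. A quantity is \textit{negligible} if it is $O(W^{-j})$ for every $j$. The sign $\lesssim$ denotes an inequality up to a constant times a power of $\log W$. The letter $\Pi$ denotes a power of $W$, changing from line to line, whose exponent does not depend on $A'$.

\subsection{An interpolation between two lattices}
Let $\mathsf B=\{0,\pm1,\pm i\}$ if $z=2\pm i$, and $\mathsf B=\{x\in\Z[i]:|x|_\infty\le1\}$ if $z=3$. The \textit{blocks} $y+\mathsf B$, $y\in z\Z[i]$, partition $\Z[i]$. Let $\omega^1$ be the indicator of the nearest-neighbor edges of $\Z[i]$. Let $\omega^0$ be the indicator of the nearest-neighbor edges of $z\Z[i]$, together with the edges from the center of each block to its other points. Thus $\omega^0$ is the coarse lattice with leaves attached. For $s\in[0,1]$ put
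\[
\omega=\omega^s=(1-s)\omega^0+s\omega^1,\qquad\dot\omega=\omega^1-\omega^0 .
\]
These weights are invariant under translations by $z\Z[i]$ and under multiplication by $i$.

Call an edge \textit{heavy} if $\omega_e\ge\frac12$. Points at bounded distance are joined by heavy paths of bounded length. So the Dirichlet energy of $\omega$ is locally comparable to the usual one, uniformly in $s$. Write $B(y,r)$ for the ball of the sup norm. We use the following standard facts.
\begin{itemize}
\item[(E1)] Resistances grow at most logarithmically. Hence $(\osc_{B(y,r)}F)^2$ is at most $C\log r$ times the energy of $F$ on the heavy edges of $B(y,r+C)$.
\item[(E2)] Let $F$ be harmonic for conductances between $\omega/4$ and $4\omega$. By Caccioppoli's inequality, its energy in $B(y,r)$ is at most $Cr'^{-2}\sum_{B(y,r+r')}F^2$ for $r'\geq C$. Together with the Poincaré inequality in annuli, this shows that the energy in $B(y,r)$ is at most a fixed fraction, less than one, of the energy in $B(y,4r)$. So the energy decays like $r^{2\alpha}$ for some absolute $\alpha\in(0,1)$.
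\end{itemize}

\subsection{A homogenization lemma}\label{SecHom}
Let $\Pb^0$ be the law of $\beta$ on $\Z[i]$ for the weights $W\omega$ and zero pinning. Let $K$ be the least odd integer above $W$, and $r_0$ the least odd multiple of $15$ above $W^{(A+1)/\alpha}$. Put $r_n=K^nr_0$, where $n$ will stay bounded. Note that $r_n\Z[i]\subset z\Z[i]$. For $y\in z\Z[i]$ we consider the \textit{tile} $\mathsf T_{n,y}=B(y,(r_n-1)/2)$ and the box $B_{n,y}=B(y,2r_n)$.

A function $v$ is \textit{$H$-harmonic} in a box if $Hv=0$ there. Its norm $\|v\|$ is its supremum within distance $3$ of the box. Let $\varphi_0^y,\varphi_1^y,\varphi_2^y$ be $H$-harmonic in $B_{n,y}$, and equal outside it to $1$ and to the two coordinates of $(x-y)/r_n$.

Put $\tau=W^{-1/3}$. The box is \textit{flat} if $\|\varphi_0^y-1\|\le\tau$. By Theorem \ref{ThmPot} (1) and Lemma \ref{LemMom}, this fails with negligible probability.

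If $v$ is $H$-harmonic, then $v/\varphi^y_0$ is harmonic for the conductances $\omega_e\varphi_0^y(e_-)\varphi_0^y(e_+)$. By the maximum principle, every sub-box of a flat box satisfies $\|\varphi_0-1\|\le3\tau$. In such a box $B=B_{n,y}$, (E1) shows that the entries of $G^B$ are $\lesssim 1/W$. By (E2), for $v,v'$ $H$-harmonic of norm at most one,
\begin{equation}\label{holder}
\sum_eD_e(v,v')^2\le C,\qquad\max_e|D_e(v,v')|\le Cr_n^{-\alpha},
\end{equation}
where $e$ runs over the pairs at distance at most $3$ that meet the tile.

Let $\kappa_e^y$ be the coefficient $\kappa_e$ of the network on $B_{0,y}$ with its complement as root. It is a function of $\beta$ in that box. For $\varpi$ a linear combination of $\omega$ and $\dot\omega$, define
\[
Q^\varpi_{0,y}(v_1,v_2,v_3,v_4)=\frac12\sum_{x\in\mathsf T_{0,y}}\sum_{e\ni x}\varpi_e\kappa_e^yD_e(v_1,v_2)D_e(v_3,v_4).
\]
Let $Q^\varpi_{n,y}$ be the sum of these forms over the tiles of level $0$ that partition $\mathsf T_{n,y}$. Its norm $\|Q_{n,y}^\varpi\|$ is the supremum of its absolute value over functions $v_j$ that are $H$-harmonic in $B_{n,y}$ and have norm at most one.

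\begin{lemma}\label{LemHom}
There is an absolute constant $C_0$ with the following property. For each fixed $n$, all large $W$ and all $s$, there is a deterministic number $\theta_n=\theta_n(s,W)$, with $|\theta_n|\le C_0$, such that the event
\[
\mathcal G_{n,y}=\big\{B_{n,y}\text{ is flat and }\|Q_{n,y}^{\dot\omega-\theta_n\omega}\|\le C_0W^{-n/5}\big\}
\]
fails with negligible $\Pb^0$-probability, uniformly in $s$.
\end{lemma}

\begin{proof}
The argument is an induction on scales, as is usual in quantitative homogenization \cite{AKM}. Every error will be proportional to the norm reached at the previous scale. This is why a crude description of the harmonic functions suffices.

For $n=0$ take $\theta_0=0$ and use \eqref{holder}. Assume the statement for $n$. Put $\nu=C_0W^{-n/5}$, $r=r_n$ and $R=Kr$, and let $y$ run over the centers of the $K^2$ tiles of level $n$ in $\mathsf T_{n+1,0}$.

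\medskip
\noindent{\bf Step 1:} We approximate harmonic functions by affine ones.
Let $F$ be harmonic in a box for conductances $\omega_e(1+O(\tau))$, with energy at most $C$. Let $\bar F$ be the $\omega$-harmonic function with the same boundary values. Testing both equations against $F-\bar F$, and then using (E1), gives
\begin{equation}\label{close}
\sum_e\omega_e(\nabla_e(F-\bar F))^2\le C\tau^2,\qquad\sup|F-\bar F|\lesssim\tau .
\end{equation}
A coordinate function becomes $\omega$-harmonic after adding a bounded periodic function. Hence in a flat box $B_{n,y}$, the functions $\varphi_1^y,\varphi_2^y$ are within $\lesssim\tau$ of the coordinates of $(x-y)/r$.

Suppose that $B_{n+1,0}$ and all the $B_{n,y}$ are flat. Write $\varphi$ for the function $\varphi_0$ of the large box. Let $v_1,\dots,v_4$ be $H$-harmonic there with norm at most one, and put $F_j=v_j/\varphi$. By (E2), \eqref{close} applies to $F_j$ in $B(0,R)$.

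The differences of $\bar F_j$ along $z$ and $iz$ are again $\omega$-harmonic. Repeated use of (E2), followed by (E1), shows that in $B(0,3R/4)$ the first differences are $\lesssim1/R$ and the second differences are $\lesssim 1/R^2$. The equation on one block then shows that the oscillation of $\bar F_j$ on a block is $\lesssim1/R$, because the quotient graph has a spectral gap uniform in $s$.

Let $\xi_{j,y}$ be the gradient defined by the first differences at $y$. Let $e_y$ be the maximum, over $j$ and $x\in B(y,2r+3)$, of $|F_j(x)-F_j(y)-\xi_{j,y}\cdot(x-y)|$. Apply (E1) to $F_j-\bar F_j$ in each of these boxes, and Taylor's formula to $\bar F_j$. We get
\begin{equation}\label{ey}
\sum_ye_y^2\lesssim\tau^2+K^2(K^{-4}+R^{-2})\lesssim\tau^2 .
\end{equation}

The functions $v_j'=v_j-F_j(y)\varphi$ are $H$-harmonic. In the norm of $B_{n,y}$, they are within $\lesssim e_y+\tau/K$ of $r\xi_{j,y}\cdot(\varphi_1^y,\varphi_2^y)$. Moreover
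\[
v_1\wedge v_2=\varphi\wedge(F_1(y)v_2'-F_2(y)v_1')+v_1'\wedge v_2' .
\]
Define $\zeta_y=r(\bar F_1(y)\xi_{2,y}-\bar F_2(y)\xi_{1,y})$. Then
\begin{equation}\label{wedge}
v_1\wedge v_2=\varphi_0^y\wedge\big(\zeta_y\cdot(\varphi_1^y,\varphi_2^y)\big)+\text{remainder}.
\end{equation}
The remainder is a sum of boundedly many terms $v\wedge v'$, with $v,v'$ $H$-harmonic in $B_{n,y}$ and $\|v\|\|v'\|\lesssim e_y+\tau/K$. We have $|\zeta_y|\lesssim1/K$, and $|\zeta_y-\zeta_{y'}|\lesssim1/K^2$ for adjacent tiles. Define $\zeta'_y$ in the same way from $v_3,v_4$.

\medskip
\noindent{\bf Step 2:} We choose $\theta_{n+1}$.
Consider the symmetric $2\times2$ matrices
\[
M_y^\varpi=\big(Q^\varpi_{n,y}(\varphi_0^y,\varphi_j^y,\varphi_0^y,\varphi_l^y)\big)_{j,l=1,2}\;\indic_{\mathcal G_{n,y}} .
\]
Their law is invariant under a quarter turn, so $\E^0[M_y^\varpi]=m^\varpi\,\mathrm{Id}$ for a number $m^\varpi$. On a flat box, the coefficients $\kappa^{y'}_e$ that appear are at least $1/4$. Also $\varphi_1^y/\varphi_0^y$ varies by at least $1/2$ along each horizontal line of the tile. Hence $m^\omega$ is bounded below by a positive absolute constant.

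Put $\theta_{n+1}=m^{\dot\omega}/m^\omega$. By \eqref{holder} it is bounded by an absolute constant. By the definition of $\mathcal G_{n,y}$, $|\theta_{n+1}-\theta_n|\le C\nu$. For $\varpi=\dot\omega-\theta_{n+1}\omega$ we therefore have $\|Q^\varpi_{n,y}\|\le C\nu$ on $\mathcal G_{n,y}$.

The matrices $M_y^\varpi$ are centered and bounded by $C\nu$. Those whose centers are congruent modulo $5r$ are independent. By Hoeffding's inequality, outside an event of negligible probability,
\begin{equation}\label{hoeff}
\Big|\sum_{y\in I}M_y^\varpi\Big|\le\nu K^{3/4}\qquad\text{for every horizontal interval $I$ of tiles.}
\end{equation}

\medskip
\noindent{\bf Step 3:} We sum over the tiles.
Assume that \eqref{hoeff} and all the $\mathcal G_{n,y}$ hold, and that $B_{n+1,0}$ is flat. The forms $Q$ are bilinear in $v_1\wedge v_2$ and $v_3\wedge v_4$. By \eqref{wedge} and \eqref{ey},
\[
\Big|Q^\varpi_{n+1,0}(v_1,v_2,v_3,v_4)-\sum_y\zeta_y\cdot M_y^\varpi\zeta_y'\Big|\lesssim\nu\sum_y\Big(\frac1K+e_y\Big)\Big(e_y+\frac\tau K\Big)\lesssim\nu\tau .
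\]
Summation by parts along each of the $K$ rows gives $|\sum_y\zeta_y\cdot M_y^\varpi\zeta'_y|\lesssim\nu K^{-1/4}$. So $\|Q^\varpi_{n+1,0}\|\le\nu W^{-1/5}$ for large $W$.
\end{proof}

\subsection{Case of a torus}
Consider a torus $\mathbb T=\Z[i]/N\Z[i]$, with $N\in z\Z[i]$, and the weights $W\omega^s$. We call $(\mathbb T,\eta,p,f)$ a \textit{test} if, with $\bar\eta=\max\eta$,
\begin{equation}\label{test}
e^{-W^{3/2}}\le W^{-A}\bar\eta\le\eta_x\le W^{-A'},\qquad1\le\eta(\mathbb T)\le W^A,\qquad0\le p\le W^A\eta .
\end{equation}
In particular $|\mathbb T|\ge W^{A'}$, $|\mathbb T|\bar\eta\le\Pi$ and $0\le F\le W^A$.

\begin{proposition}\label{PropKey}
If $A'$ is large enough, then for all large $W$ and all $s$ there is $\theta=\theta(s,W)$, with $|\theta|\le C_0$, such that for every test
\[
\Big|\sum_e(\dot\omega_e-\theta\omega_e)\rho_e\Big|\le W^{-A}\Big(1+\sum_e\omega_e\rho_e\Big).
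\]
\end{proposition}

\begin{proof}
Fix $n=5A+10$ in Lemma \ref{LemHom}, and put $\theta=\theta_n$ and $r=r_n$. For a block center $y$, let $B=B_{n,y}$ and $\mathcal G=\mathcal G_{n,y}$. Let $U$ be the union of the blocks centered at $y+zx$, $|x|_\infty\le4r$. It contains $B(y,3r)$, and resistances inside it are $\lesssim1/W$. Put $\Omega=\osc_Ut$ and
\[
Z_y=\frac12\sum_{x\in\mathsf T_{n,y}}\sum_{e\ni x}(\dot\omega_e-\theta\omega_e)\kappa_eD_e^2,\qquad S_y=\sum_{e\subset U}\omega_e\kappa_eD_e^2 .
\]
In Step 1 we show that the sources $\eta$ and $p$ are small. In Step 2 we bound $Z_y$ by a small multiple of $S_y$ on a good event. In Step 3 we show that the complementary event remains unlikely when weighted by $D_e^2$. Step 4 sums over $y$.

\medskip
\noindent{\bf Step 1:}
Apply \eqref{second} to a set of the same shape as $U$, with radius of order $W^{A'/3}$. This gives
\begin{equation}\label{sources}
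\sum_{x\in\mathbb T}\bar\eta^2(1+\E[\psi_x^2])\le\Pi W^{-2A'/3}.
\end{equation}
By the density in Theorem \ref{ThmPot} and the positivity of $G^B$, the law of $\beta_B$ is at most $e^{\eta(B)}\le2$ times its law under $\Pb^0$. So $\mathcal G^c$ has negligible probability. It is independent of $\fff_U$.

\medskip
\noindent{\bf Step 2:}
We claim that on $\mathcal G\cap\{\Omega\le1\}$,
\begin{equation}\label{good}
|Z_y|\lesssim W^{-A-1}S_y+\Pi\bar\eta^2(1+\psi_y^2).
\end{equation}
If $\psi_y^2\le\bar\eta$, then $|D_e|\le\Pi\bar\eta$ and the claim is clear. Assume $\psi_y^2>\bar\eta$. On the heavy edges of $U$, $\kappa_e$ is bounded below. Hence the sum of $D_e^2$ over the edges meeting the tile is at most $CS_y$, and (E1) gives $\psi_y^4(\osc_{B(y,2r+3)}F)^2\lesssim S_y$.

The functions $\tilde\psi=\psi-G^B\eta$ and $\tilde u=u-G^Bp$ are $H$-harmonic in $B$. They satisfy $0\le\tilde\psi\le\psi$ and $0\le\tilde u\le u$, and differ from $\psi$ and $u$ by at most $\Pi\bar\eta$. So
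\begin{equation}\label{tilde}
|D_e-D_e(\tilde u,\tilde\psi)|\le\Pi\bar\eta\psi_y .
\end{equation}

Next let $e=\{x,x'\}$ meet a tile $\mathsf T_{0,y'}\subset\mathsf T_{n,y}$, and put $B'=B_{0,y'}$. We compare $\kappa_e$ with $\kappa_e^{y'}$. By \eqref{holder} for $\tilde\psi$ and $\varphi_0^{y'}$, the two values of $\delta_e$ differ by at most $Cr_0^{-\alpha}+\Pi\bar\eta^{1/2}\le CW^{-A-1}$.

For $\sigma_e$, write $\sigma_e=\langle d,Gd\rangle$ with $d=e^{-\delta_e/2}\indic_x-e^{\delta_e/2}\indic_{x'}$. The voltage of a unit current from $x$ to $x'$, with the root grounded, is bounded by $R_\psi(x,x')$. Hence $|Gd|\le C\sigma_e\le C$ on $U$. The function $v=Gd-G^{B'}d$ is therefore $H$-harmonic in $B'$ and bounded by $C$. By \eqref{holder} again,
\[
|\langle d,v\rangle|=|D_e(v,\psi)|/\sqrt{\psi_x\psi_{x'}}\le CW^{-A-1}.
\]
Replacing $\delta_e$ by its local value changes $\langle d,G^{B'}d\rangle$ by at most $CW^{-A-1}$, and produces the local value of $\sigma_e$. Thus $|\kappa_e-\kappa^{y'}_e|\le CW^{-A-1}$.

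With \eqref{tilde}, this shows that $Z_y$ equals $Q_{n,y}^{\dot\omega-\theta\omega}(\tilde u,\tilde\psi,\tilde u,\tilde\psi)$ up to an error allowed in \eqref{good}. This form is unchanged when $\tilde u$ is replaced by $\tilde u-F_y\tilde\psi$. On $\mathcal G$ its absolute value is at most
\[
W^{-A-1}\|\tilde\psi\|^2\|\tilde u-F_y\tilde\psi\|^2\lesssim W^{-A-1}S_y+\Pi\bar\eta^2\psi_y^2 .
\]
This proves \eqref{good}.

\medskip
\noindent{\bf Step 3:}
Condition on $\fff_U$, and use the notation \eqref{schur}. Put
\[
m=\check\eta(U),\qquad T=\langle\check\eta,\psi_U\rangle,\qquad\mathfrak a=\min_{\lambda\in\mathbb R}\sum_{x\in U}|\check p_x-\lambda\check\eta_x| .
\]
We will see that both the contribution of the bad event and the mean of $f''(X)S_y$ are governed by
\[
\Xi=f''(X_0)\,\mathfrak a^2\,\E[(T/m)^2|\fff_U]=f''(X_0)\,\mathfrak a^2(1+1/m).
\]
The equations for $u$ and $\psi$ on $U$ give
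\begin{equation}\label{kirch}
\sum_{x'\in U}\check W_{x,x'}\psi_x\psi_{x'}(F_x-F_{x'})+\check\eta_x\psi_xF_x=\check p_x\psi_x .
\end{equation}
So $F-\lambda$ is the voltage created by the sources $\psi_x(\check p_x-\lambda\check\eta_x)$. The current through an edge is at most the total absolute source, which is at most $\mathfrak a\max_U\psi$ for the best $\lambda$. Since the heavy edges connect $U$,
\[
|D_{\{x,x'\}}|\le\Pi e^{3\Omega}\mathfrak a\,T/m\qquad\text{for all }x,x'\in U.
\]
Also $f''(X)\le f''(X_0)$. By \eqref{osc}, which holds conditionally on $T$, the event $\{\Omega>1\}$ contributes a negligible multiple of $\Xi$ to $\E[f''(X)|Z_y|\,|\fff_U]$.

On $\{\Omega\le1\}$, all entries of $G^B$ are at most $1$, by (E1). Condition also on a value of $\beta_B$ with this last property. By Schur's formula and Lemma \ref{LemT}, $T$ is the sum of $\langle\eta,G^B\eta\rangle\le m$ and of an inverse Gaussian whose mean and variance are at most $m+\Pi\eta(B)\le\Pi m$. Its conditional second moment is then at most $\Pi(m^2+m)$. Since $\mathcal G$ depends only on $\beta_B$, Step 1 gives
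\begin{equation}\label{bad}
\E\big[f''(X)|Z_y|\indic_{\mathcal G^c\cup\{\Omega>1\}}\,\big|\,\fff_U\big]\le(\text{negligible})\cdot\Xi .
\end{equation}

For the lower bound, let $\mathcal N\in\fff_U$ be the event that $\check\eta_x+\sum_{x'\ne x}\check W_{x,x'}\le W^3$ for all $x\in U$. On $\mathcal N$, \eqref{kirch} and the choice $\lambda=F_y$ give
\[
\mathfrak a\le\Pi(1+\max_U\psi)\osc_UF .
\]
Suppose in addition that $\Omega\le1$ and $m/2\le T\le W(1+m)$. Then some heavy edge of $U$ satisfies $|D_e|\ge\mathfrak aT/(m\Pi)$. Also $X-X_0\le W^AT\le\Pi$, so that $f''(X)\ge f''(X_0)/\Pi$. As $\E[T^3|\fff_U]=m^3+3m^2+3m$, these values of $T$ carry at least half of its second moment. Using \eqref{osc} once more, we obtain
\begin{equation}\label{lower}
\Xi\le\Pi\,\E[f''(X)S_y|\fff_U]\qquad\text{on }\mathcal N.
\end{equation}

It remains to discard $\mathcal N^c$. Let $\psi'$ be the field of the network on $\mathbb T\setminus U$ given by Theorem \ref{ThmPot} (1). The sum in the definition of $\mathcal N$ is at most $CW+\sum_{x'\notin U}W_{x,x'}\psi'_{x'}$. Each $\psi'_{x'}$ is conditionally inverse Gaussian with mean one and shape at least $W_{x,x'}$. So $\E[e^{W_{x,x'}\psi'_{x'}/2}]\le e^W$, and $\Pb(\mathcal N^c)\le e^{-W^2/3}$. On the other hand, $|D_e|\le W^A\psi_{e_-}\psi_{e_+}$, and both $|\mathbb T|$ and $\E[\psi_x^8]$ are at most $e^{CW^{3/2}}$. By the Cauchy-Schwarz inequality, $\sum_y\E[|Z_y|\indic_{\mathcal N^c}]$ is negligible.

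\medskip
\noindent{\bf Step 4:}
Sum over all block centers $y\in\mathbb T$. Every vertex lies in exactly $r^2/|z|^2$ of the tiles $\mathsf T_{n,y}$, and every edge lies in at most $Cr^2$ of the sets $U$. By \eqref{sources}, \eqref{good}, \eqref{bad} and \eqref{lower},
\[
\Big|\sum_e(\dot\omega_e-\theta\omega_e)\rho_e\Big|\lesssim W^{-A-1}\sum_e\omega_e\rho_e+\Pi W^{-2A'/3}.
\]
Choosing $A'$ large finishes the proof.
\end{proof}

\subsection{A running coupling}\label{SecRun}
The number $\theta$ is the same for all tests. We can therefore determine its effect from one test that is computable. This is the finite volume coupling of Lüscher, Weisz and Wolff \cite{LWW}, adapted to our setting.

Take the nearest-neighbor torus $\Z[i]/N\Z[i]$ with weight $W$. Assume that $|N|$ is large and at most a fixed power of $W$, and that $h/W\in[\frac12,2]$. Let
\begin{equation}\label{calib}
\eta_x=h|N|^{-2},\qquad p_x=|N|^{-2}(1+\chi_x),\qquad\chi_x=\cos(2\pi\operatorname{Re}(x/N)).
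\end{equation}
The function $\chi$ is an eigenfunction of the lattice operator $-\Delta$, with eigenvalue $\lambda_N|N|^{-2}$, where $\lambda_N=4\pi^2+O(|N|^{-2})$. Define $g_N(W)$ by
\[
\Var X=\frac1h+\frac1{2(h+\lambda_Ng_N(W))}.
\]
Let $\gamma_N(v)$ be the entry of $(-\Delta+v|N|^{-2})^{-1}$ at two neighboring vertices. By the standard asymptotics of the planar Green function, there is a smooth function $\gamma$ such that, uniformly in $v\in[\frac12,2]$ and in the argument of $N$,
\begin{equation}\label{green}
\gamma_N(v)=\frac{\log|N|}{2\pi}+\gamma(v)+o(1),\qquad\gamma_N'(v)=\gamma'(v)+O(1/|N|).
\end{equation}

\begin{lemma}\label{LemRun}
With derivatives taken at fixed $h$,
\[
g_N(W)=W-\gamma_N(h/W)+O(W^{-1/3}),\qquad g_N'(W)=1-\partial_W[\gamma_N(h/W)]+O(W^{-4/3}).
\]
\end{lemma}
\begin{proof}
Let $L_1$ be $L_\psi$ for $\psi\equiv1$, and $G_0=L_1^{-1}$. Put $\phi=\psi-1$ and $\tau'=W^{-9/20}$. Since $G_0(x,x)\lesssim1/W$, Lemma \ref{LemMom} shows that the event $\|\phi\|_\infty>\tau'$ makes a negligible contribution to all expectations below. We discard it. For real or complex $\phi$ with $\|\phi\|_\infty\le\frac1{10}$,
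\begin{equation}\label{neumann}
L_\psi^{-1}=G_0^{1/2}(\mathrm{Id}+E)G_0^{1/2},\qquad\|E\|_{\rm op}\le C\|\phi\|_\infty .
\end{equation}

We first claim that if $J$ is holomorphic and bounded by $C$ on this polydisc, then
\begin{equation}\label{taylor}
\E[J(\phi)]=J(0)+\frac12\sum_{x,y}\partial_x\partial_yJ(0)G_0(x,y)+O(W^{-4/3}).
\end{equation}
By Cauchy's estimates, the Taylor remainder is $O(\tau'^3)$, and the first two differentials are bounded for the sup norm. The linear term has mean zero. In the quadratic term we use $\E[\phi_x\phi_y]=\E[G(x,y)]$. If $\xi$ is an independent standard Gaussian vector, then $G$ is the cross-covariance, given $\psi$, of $\psi G_0^{1/2}\xi$ and $\psi G_0^{1/2}(\mathrm{Id}+E)\xi$. In quadratic mean, the sup norm of $G_0^{1/2}\xi$ is $\lesssim W^{-1/2}$, and its sup distance to these two vectors is $\lesssim\tau'W^{-1/2}$. So replacing $G$ by $G_0$ costs $\lesssim\tau'/W$. This proves \eqref{taylor}.

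Let $q=|N|^{-2}\chi$. Since $\E[G]\eta=1$, we have $\Var X=1/h+\E\langle q,Gq\rangle$. By \eqref{neumann}, $J=W\langle q\psi,L_\psi^{-1}q\psi\rangle=W\langle q,Gq\rangle$ is bounded. To compute its Hessian, write
\[
H=L_1-\operatorname{diag}\big((L_1\phi)/(1+\phi)\big),\qquad v=G_0q=\chi/(h+\lambda_NW).
\]
The second order term of $\langle q,Gq\rangle$, contracted with $G_0$, is
\[
-\sum_xv_x^2+\sum_{x,y}v_xL_1(x,y)G_0(x,y)v_y=\gamma_N(h/W)\sum_e(\nabla_ev)^2,
\]
because the matrix with entries $L_1(x,y)G_0(x,y)$ has row sums equal to one. Thus
\begin{equation}\label{expand}
\Var X=\frac1h+\frac1{2(h+\lambda_NW)}+\frac{\lambda_N\gamma_N(h/W)}{2(h+\lambda_NW)^2}+O(W^{-7/3}).
\end{equation}

We next show that this expansion may be differentiated. By Lemma \ref{LemDer}, $\partial_W\Var X=-2\sum_e\E[\kappa_eD_e^2]$, the sum being over the edges of the torus. Here
\[
\kappa_e=k(\delta_e,0)+\partial_\sigma k(0,0)R_1(e)+O(\tau'/W),
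\]
where $R_1$ is $R_\psi$ for $\psi\equiv 1$. By \eqref{neumann}, $\sum_e|D_e|^2\le CW^{-2}$ on the polydisc. Apply \eqref{taylor} to $W^2\sum_ek(\delta_e,0)D_e^2$, and evaluate the term in $R_1$ at $\phi=0$. Up to $O(W^{-10/3})$, we find that $\partial_W\Var X$ is the sum of two continuous functions of $(W,h)$, homogeneous of degrees $-2$ and $-3$.

For fixed $N$, both expansions remain valid as $(W,h)\to\infty$ along rays. Integrating in $W$ and comparing with \eqref{expand} identifies the two functions as the derivatives of the explicit terms of \eqref{expand}. Solving for $g_N$ and $g'_N$ gives the lemma.
\end{proof}

\subsection{Case of the plane}
We now prove Theorem \ref{ThmStep}. Given $W$, put $N=\lceil W^{A'}\rceil$. The \textit{calibration test} of $W$ is \eqref{calib} on $\Z[i]/zN\Z[i]$, with $h=W$ and $f=x^2/2$. With these $N$ and $h$ fixed, define $\iota(w)$ for $|w-W|\le1$ by
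\[
g_{zN}(\iota(w))=g_N(w).
\]
By Lemma \ref{LemRun} and \eqref{green},
\begin{equation}\label{iota}
\iota(w)=w+\frac{\log|z|}{2\pi}+o(1),\qquad\iota'(w)=1+O(W^{-4/3}).
\end{equation}
Set $R_z(W)=\iota(W)$. This gives \eqref{oneloop}.

Take any data satisfying \eqref{test} for all weights $w\in[e^{-C_0-1}W,e^{C_0+1}W]$; the calibration test is an example. Let $\mathcal U(s,w)$ be the value of $\E[f(X)]$ for the weights $w\omega^s$. By Lemma \ref{LemDer},
\[
\partial_s\mathcal U=-w\sum_e\dot\omega_e\rho_e,\qquad\partial_w\mathcal U=-S,\qquad S=\sum_e\omega^s_e\rho_e .
\]

We first identify the endpoint $s=0$. At a leaf $x$ with edge $e$, the equations $H\psi=\eta$ and $Hu=p$ give $W_e|D_e|=|p_x\psi_x-\eta_xu_x|\le\Pi\bar\eta\psi_x$. Raise the weights of all leaf edges from $W$ to infinity. By Lemma \ref{LemDer} and \eqref{sources}, $\E[f(X)]$ changes by at most $W^{-A}$ if $A'$ is large. Conditioning on the potential at the leaves identifies the limit. It is the coarse torus, with $\eta$ and $p$ summed over blocks. Call its value $\mathcal U_{\rm c}(W)$.

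Put $\vartheta=W^{1-A}$. Apply Proposition \ref{PropKey} to the given data and to the calibration test. The resulting inequalities are convex in $\theta$, and they are strict when the factor $w^{-A}$ is replaced by $\vartheta$. A partition of unity thus yields a continuous function $\theta(s,w)$, bounded by $C_0$, that satisfies both with the factor $\vartheta$. By Peano's theorem there are solutions of
\[
\frac{dw^\pm}{ds}=w^\pm\big(-\theta(s,w^\pm)\pm\vartheta\big),\qquad w^\pm(0)=W,\qquad 0\le s\le 1.
\]
Along them, $\pm\,d\mathcal U/ds\le w^\pm\vartheta$ and $|d\mathcal U/ds|\le w^\pm\vartheta(1+2S)$. The first bound gives
\begin{equation}\label{sand0}
\mathcal U(1,w^+(1))-CW^{2-A}\le\mathcal U_{\rm c}(W)\le\mathcal U(1,w^-(1))+CW^{2-A}.
\end{equation}

We use the second bound for the calibration test. There, for all $s$,
\[
S\le w^{-1}\E[\max\psi^2\,\langle p,Gp\rangle]\le CW^{-2}\E[\max\psi^3]\le1,
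\]
by Lemma \ref{LemMom} with $j$ of order $\log W$. So for this test, $\mathcal U(1,w^\pm(1))=\mathcal U_{\rm c}(W)+O(W^{2-A})$. Its block sums coincide with \eqref{calib} on $\Z[i]/N\Z[i]$, up to $O(N^{-3})$ per vertex in $p$. The variance is monotone in the weight, with derivative of order $W^{-2}$ near $W$. It follows that $|w^\pm(1)-R_z(W)|\le W^{-2}$. By monotonicity, \eqref{sand0} becomes
\begin{equation}\label{sand}
\mathcal U(1,R_z(W)+W^{-2})-CW^{2-A}\le\mathcal U_{\rm c}(W)\le\mathcal U(1,R_z(W)-W^{-2})+CW^{2-A}.
\end{equation}

For $|W'-W|\le1$, apply \eqref{sand} at $W'$ to the calibration test of $W$. It gives $R_z(W')=\iota(W')+O(W^{-2})$. So \eqref{slow} follows from \eqref{iota}.

Finally, let $(\varepsilon,h,p)$ satisfy \eqref{adm}, with $A_0=A'$. Replace the lattices of meshes $\varepsilon$ and $\varepsilon/z$ by tori of side about $W^{100}$ in the plane. The fine one satisfies \eqref{test} in the required range of weights. By Lemma \ref{LemExit}, this replacement changes $X$ by $O(W^{-96})$ in $L^1$. Since $\|X\|_{L^3}=O(W^6)$, interpolation shows that $\E[f(X)]$ changes by $O(W^{-10})$.

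If $z=3$, the block sums of the fine $\eta$ and $p$ are exactly the coarse ones. If $z=2\pm i$, they differ from them by $O(W|\varepsilon|^3)$ per vertex. By \eqref{lipeta} and the bound on $\Var X$, this changes $\E[f(X)]$ by $O(W^{-10})$. The theorem now follows from \eqref{sand}. \qed

\section{Proof of Theorems \ref{ThmMain} and \ref{ThmVRJP}}\label{SecLimit}

\subsection{The scale function}
Let $b(W)$ be the piecewise linear interpolation of $R_3(j)-j$ at the integers $j\ge j_0$, with $j_0$ large. Define
\[
\Lambda(W)=\int_{j_0}^W\frac{\log3}{b(w)}\,dw,\qquad a(W)=e^{-\Lambda(W)}.
\]
By \eqref{oneloop}, $\Lambda'\to2\pi$. By \eqref{slow}, $b'=O(W^{-4/3})$ and
\[
\Lambda(R_3(W)\pm W^{-2})=\Lambda(W)+\log3+O(W^{-4/3}).
\]
Each application of Theorem \ref{ThmStep} increases $W$ by an amount between $\frac1{10}$ and $1$, and preserves \eqref{adm}. After any number of steps with $z=3$, the accumulated errors are $O(W^{-1/3})$ in $\Lambda$ and $O(W^{-4})$ in $\vvv$.

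Start these iterations from $W\pm W^{-1/4}$, assuming \eqref{adm} at these two weights. By monotonicity, for all $k\ge0$ and for $W'$ defined by $a(W')=3^{-k}a(W)$,
\begin{equation}\label{iter}
\vvv(W+W^{-1/4},\varepsilon)-W^{-3}\le\vvv(W',3^{-k}\varepsilon)\le\vvv(W-W^{-1/4},\varepsilon)+W^{-3}.
\end{equation}

\subsection{Convergence}
Fix $h$ as in Theorem \ref{ThmMain} and a compactly supported Lipschitz $p\geq 0$. Replacing $\varepsilon$ by $e^v\varepsilon$, for a small complex $v$, amounts to replacing $h$ and $p$ by $|e^v|^2h(e^v\cdot)$ and $|e^v|^2p(e^v\cdot)$. By \eqref{lipeta} and the bound on $\Var X$,
\begin{equation}\label{dil}
|\vvv(W,e^v\varepsilon)-\vvv(W,\varepsilon)|\le C|v|,
\end{equation}
uniformly in $W$ and in small $\varepsilon$.

Let $(W_j,\varepsilon_j)$ and $(W_j',\varepsilon_j')$ satisfy \eqref{regime}, with $\vvv$ tending to $v$ and $v'$ respectively. We show that $v'\le v$. By symmetry, this proves that $\vvv$ converges.

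The semigroup generated by $2+i$ and $2-i$ is dense in the compact group $\C^*/3^\Z$. Indeed its closure is a group containing $5$ and $(2+i)/(2-i)$. The ratio $\log5/\log3$ is irrational, and $(2+i)/(2-i)$ is not a root of unity. So for every $\delta>0$ there is a finite subset $\mathcal Z$ of the semigroup with the following property. For every $j$ and all large enough $j'$, there are $\zeta\in\mathcal Z$ and $k\geq 0$ such that
\[
\varepsilon'':=\frac{\varepsilon_j}{3^k\zeta}=e^{2\delta+\delta'}\varepsilon'_{j'},\qquad \delta'\in\C,\quad|\delta'|\le\delta .
\]
Apply Theorem \ref{ThmStep} once for each factor of $\zeta$, and then \eqref{iter}. Using \eqref{oneloop} and $\Lambda'\to2\pi$, we find $W''$ such that
\[
\vvv(W'',\varepsilon'')\le\vvv(W_j,\varepsilon_j)+o(1),\qquad a(W'')=(1+o(1))|\varepsilon''|,
\]
as $j\to\infty$, uniformly in $j'$. Since $|\varepsilon''|\ge e^\delta|\varepsilon'_{j'}|$, we have $W''\le W'_{j'}$ for large $j$ and $j'$. Monotonicity and \eqref{dil} give $v'\le v+C\delta$. Let $\delta\to0$.

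The measures $\Psi_{W,\varepsilon,h}$ are tight, and all moments of $X$ are bounded. We have shown that $\E[\log(1+\lambda X)]$ converges for every $\lambda>0$. This function of $\lambda$ determines the law of $X$, since its derivative gives the Stieltjes transform. Hence the Laplace functionals converge, and so do the measures. The limit has mean Lebesgue.

It does not depend on the argument of $\varepsilon$, which gives covariance under rotations. Covariance under translations and reflections is inherited from the lattice, by \eqref{lipeta}.

\subsection{Properties of the limit}
We begin with the absence of atoms. Let $\varepsilon=a(W)$, and let $S$ be the union of the cells $S_x$ that meet a fixed square. Take $f=x^2/2$ and $p=\sum_x(1+\mathsf s_x)\indic_{S_x}$, with signs $\mathsf s_x=\pm1$. Let $k\to\infty$ in the upper bound of \eqref{iter}, which is allowed because $\Psi_h$ a.s.\ does not charge the boundaries of the cells. Averaging over the signs gives
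\[
\E[\Psi_h(S)^2]+\sum_x\E[\Psi_h(S_x)^2]\le\E[\Psi'(S)^2]+\sum_x\varepsilon^4\E[\psi_x^2]+2W^{-3},
\]
where $\Psi'=\Psi_{W-W^{-1/4},\varepsilon,h}$ has density $\psi$. As $W\to\infty$, the first terms on both sides have the same limit. By \eqref{second} with a box of side $W$, the last sum tends to zero. The sum on the left bounds the expected sum of the squared atoms in the square. So there are no atoms, and (1) is proved.

For (3), the measure $r_h^{-2}\Psi_h(r_h\,\cdot)$ is the limit of $\Psi_{W',a(W')/r_h,W_h}$ as $W'\to\infty$. Choose $W$ such that $\varepsilon:=a(W)/r_h=W^{-A_0-1}$. Then $W\sim W_h$ as $h\to\infty$. By \eqref{iter}, the variance in (3) lies, up to $O(W^{-3})$, between the lattice variances at mesh $\varepsilon$ and weights $W\pm W^{-1/4}$.

By Lemma \ref{LemExit}, these may be computed on a torus of size polynomial in $W$. There $G_0(x,x)\lesssim1/W$, and Lemma \ref{LemMom} and \eqref{neumann} give
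\[
\Var X=\E\langle p\psi,L_\psi^{-1}p\psi\rangle=\langle p,G_0p\rangle+o(1/W).
\]
Since $W\langle p,G_0p\rangle\to\langle p,(1-\Delta)^{-1}p\rangle$, this proves (3).

By polarization, (2) holds for large constant $h$. By \eqref{iso}, the covariances of non-negative functions are non-increasing in $h$. So (2) holds for every $h$. \qed

\subsection{The process}
We first prove tightness of $Y^\varepsilon_\zeta$. For constant $h$ and a union of cells $S$, \eqref{iso} says that $h\Var\Psi_{W,\varepsilon,h}(S)/|S|$ is the probability that the rescaled process, started uniformly in $S$, lies in $S$ at time $\zeta$.

Take a large $W_0$, the mesh $a(W_0)$, and for $S$ a centered square of side about $W_0$. By Lemma \ref{LemExit}, this probability is $1-O(W_0^{-1/4})$ at the weight $W_0+W_0^{-1/4}$. By the lower bound in \eqref{iter}, the same is true of its limit under \eqref{regime}. As $W_0$ is arbitrary, $Y^\varepsilon_\zeta$ is tight. The mean of $\mu_\zeta^\varepsilon$ is $1/h$ times the law of $Y_\zeta^\varepsilon$, so $\mu_\zeta^\varepsilon$ is tight as well.

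Let $p,q,g\ge0$ be Lipschitz with compact support. By \eqref{iso},
\[
\int p(x)\,\E\Big[q(x+Y_\zeta^\varepsilon)e^{-\int g(x+y)\mu_\zeta^\varepsilon(dy)}\Big]dx\ \longrightarrow\ h\Cov(\Psi_{h+g}(p),\Psi_{h+g}(q)).
\]
With tightness, this gives joint convergence of the starting point, the endpoint and the occupation measure, when the starting point has density $p$. Translating the starting point back to the origin, we get the convergence of $(Y^\varepsilon_\zeta,\mu^\varepsilon_\zeta)$. The limit does not depend on the argument of $\varepsilon$, so it is rotation invariant.

The total mass of $\mu_\zeta^\varepsilon$ is $\zeta$, and $t\mapsto\mu_t^\varepsilon$ is $1$-Lipschitz in total variation. Conditioning on $\zeta\in[t,t+\delta]$ and letting $\delta\to0$ gives the convergence of $\mu_t^\varepsilon$. The last assertion of Theorem \ref{ThmVRJP} follows from the display above with $g=0$ and from the polarized form of Theorem \ref{ThmMain} (3). \qed

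\end{document}
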